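\documentclass{article}
\usepackage{a4,amsmath,amssymb,amsthm}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Qb{\overline{\mathbb{Q}}}
\def\cM{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cV{\mathcal{V}}
\def\cN{\mathcal{N}}
\def\pH{{}^{p}\!H}
\def\RG{R\Gamma}
\def\rk{\operatorname{rk}}
\def\Gr{\operatorname{Gr}}
\def\Sym{\operatorname{Sym}}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\GD{\mathrm{GD}}
\def\dg{\delta_{\mathrm{gen}}}
\def\fr#1{\langle #1\rangle}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{coro}{Corollary}

\title{On the periods of cyclic covers and the conjecture\\ of Gross-Deligne in each degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

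\begin{abstract}
For a variety with an automorphism of finite order, Maillot-R\"ossler and Fres\'an related values of the $\Gamma$-function to the alternating product, over all cohomological degrees, of the determinants of periods. We separate the degrees, in any dimension, under a topological condition on the quotient. Once the quotient and the branch locus are fixed, the condition holds for every cyclic cover whose order is prime to a certain integer. In degree two, and in all degrees for threefolds, only finitely many covers are left out. The proof shows that the possible error in the Gross-Deligne formula does not change when the monodromy character of the cover is deformed with constant Betti number.
\end{abstract}

\parindent=0pt
\parskip=3pt

\section{Introduction}

Varieties will be quasi-projective and defined over $\Qb\subseteq\C$. Let $n\geqslant 3$, $\zeta:=e^{2\pi i/n}$ and $E:=\Q(\zeta)$. Let $M$ be a piece of the rational cohomology of a variety, with its mixed Hodge structure and its de Rham $\Qb$-structure, and suppose that $E$ acts on $M$ and respects both. For $u\in(\Z/n)^\times$, let $M_u\subseteq M\otimes_\Q\C$ be the subspace where $\zeta$ acts by $\zeta^u$. We write $P_u(M)\in\C^\times/\Qb^\times$ for the determinant of a de Rham basis of $M_u$ in a Betti basis, both taken over $\Qb$, and we put
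$$
p_M(u):=\sum_p p\cdot\dim\Gr_F^pM_u .
$$
The sum $p_M(u)+p_M(-u)$ is independent of $u$. By \cite[Lemme 6.12]{SGA} there is therefore a function $\epsilon:\Z/n\to\Q$ such that $p_M(u)=\sum_a\epsilon(a)\fr{ua/n}$ for all $u$, where $\fr{\cdot}$ is the fractional part. The period conjecture of Gross-Deligne \cite[p. 205]{Gross}, applied to $\det_E M$, is the following statement.

\medskip
{\bf Conjecture $\GD(M)$.} {\it For all $u\in(\Z/n)^\times$, the equality
$$
P_u(M)=\prod_{a\in\Z/n}\Gamma\bigl(1-\fr{ua/n}\bigr)^{\epsilon(a)}
$$
holds in $\C^\times/\Qb^\times$.}
\medskip

The right side does not depend on the choice of $\epsilon$ \cite{KO}. We call {\it defect} of $M$ the quotient $\delta(M)$ of the left side by the right side for $u=1$. The group $\C^\times/\Qb^\times$ is a $\Q$-vector space, and defects will be written additively.

Now let $X$ be a connected projective variety with an automorphism $g$ of order $n$. Let $X^\circ$ be the open subset where the group generated by $g$ acts freely, and let $U$ be the quotient of $X^\circ$. We assume that $X$ is smooth or, more generally, that $X^\circ$ is smooth and $X$ has quotient singularities. Let $H^k(X,g)$ be the part of $H^k(X,\Q)$ where the eigenvalues of $g^*$ are primitive $n$-th roots of unity, with $\zeta$ acting as $g^*$. Our subject is the conjecture $\GD(H^k(X,g))$ for a single $k$.

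It is useful to fix $U$ and to let the cover vary. For a smooth connected variety $U$, put
$$
\Pi(U):=\Hom(\pi_1(U(\C)),\C^\times),\qquad h^k(\chi):=\dim H^k(U,L_\chi),
$$
where $L_\chi$ is the local system of rank one with monodromy $\chi\in\Pi(U)$. A {\it $k$-stratum} is a connected component of a level set of $h^k$. There are finitely many of them. If $\chi^n=1$, then $L_\chi$ can be taken with coefficients in $E$, as a direct factor of the direct image of the constant sheaf under a cyclic cover. This gives a meaning to
$$
\Delta_k(\chi):=\delta\bigl(H^k(U,L_\chi)\bigr).
$$
If $\chi$ is a character defining the cover $X^\circ\to U$, then $\GD(H^k(X,g))$ says that $\Delta_k(\chi^u)=0$ for all $u$ (Lemma \ref{ident}). We prove the following.

\begin{thm1}
Let $U$ be a smooth connected variety and let $k\geqslant 0$.
\begin{description}
\item[(i)] The function $\Delta_k$ is constant on the characters of finite order in each $k$-stratum. In particular it takes finitely many values.
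\item[(ii)] If $\chi$ has finite order and lies in the same $k$-stratum as $\chi^{-1}$, then $\Delta_k(\chi)=0$.
\item[(iii)] There is an integer $N(U)\geqslant1$, depending only on the homotopy type of $U(\C)$, such that $\Delta_k(\chi)=0$ for all $k$ and all $\chi$ of order $n$ with $\gcd(n,N(U))\leqslant2$.
\end{description}
Thus, for a pair $(X,g)$ as above with $\gcd(n,N(U))\leqslant 2$, the conjecture $\GD(H^k(X,g))$ holds for every $k$.
\end{thm1}

In degree two no condition on the order is needed.

\begin{thm2}
Let $U$ be a smooth connected variety and let $\chi\in\Pi(U)$ be of finite order. If the $2$-stratum of $\chi$ is not a point, then $\Delta_2(\chi)=0$. In particular $\Delta_2$ vanishes outside a finite set.
\end{thm2}

\begin{coro}
Let $U$ be a smooth connected threefold. All but finitely many connected cyclic \'etale covers $U'\to U$ have the following property. If $X$ is a smooth projective variety birational to $U'$, and a generator of the Galois group extends to an automorphism $g$ of $X$, then $\GD(H^k(X,g))$ holds for every $k$.
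\end{coro}

Gross \cite{Gross} computed periods by deforming an abelian variety. Here it is the character that moves. The irreducible components of the strata are open in translates of the character groups of semi-abelian varieties $G$ to which $U$ maps. For a general character in such a component, the generic vanishing theorem identifies $H^k$ with the {\it total} cohomology of one perverse sheaf on $G$, and the product formula of Saito and Terasoma \cite{ST} controls the defect of the latter. The main step is to reach the characters of the stratum for which generic vanishing fails. We do so by defining the defect of a module over the completed group algebra of $\pi_1(G)$ and showing that it is zero for the torsion modules which measure this failure.

The first result for general pairs $(X,g)$ is due to Maillot and R\"ossler \cite[Th. 1]{MR}. It concerns the absolute value of $\prod_kP_u(H^k(X,g))^{(-1)^k}$. Fres\'an \cite[Th. A]{Fresan}, following a suggestion of Bloch, deduced from \cite{ST} the Gross-Deligne formula for this alternating product, and noted that his method does not separate the degrees. For abelian varieties the conjecture follows from the work of Anderson \cite{Anderson} and Deligne \cite{DMOS}; Kahn and Otsubo \cite[Th. 4.39]{KaO} give a precise form for all motives of abelian type. Together these results cover the individual degrees when $X$ is a surface, when its motive is of abelian type, or when only one degree contributes. None of these restrictions is present in Theorem 1. Determinants of Mellin transforms on tori were studied by Loeser and Sabbah \cite{LS} and by Gabber and Loeser \cite{GL}, and our point of view owes much to their work.

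The last section contains the applications to the period conjecture, among them the formula of \cite{MR} in a single degree. We do not prove $\GD(H^k(X,g))$ for all pairs $(X,g)$; the final remark says what is left.

\section{Preliminaries}

\subsection{Mixed sheaves and formal properties of the defect}

We use M. Saito's mixed Hodge modules with de Rham structure over $\Qb$ (see \cite[Sec. 1]{SaitoA} and \cite{SaitoF}, which build on \cite{SaitoM}). We keep only the objects of geometric origin, that is, those obtained from constant sheaves by the six operations, Tate twists and passage to subquotients. They form an abelian category $\cM(Z)$ for each variety $Z$, with the following properties.
\begin{description}
\item[(a)] There is a faithful exact functor from $\cM(Z)$ to perverse sheaves on $Z(\C)$. The categories $D^b\cM(Z)$ carry the six operations, compatibly with this functor, and base change, duality and the projection formula hold. We write $\pH^k$ for the cohomology objects and $\mathbb{D}$ for the duality.
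\item[(b)] Objects have a weight filtration. Pure objects are semisimple and have polarisations defined over $\Qb$, and the decomposition theorem holds for projective morphisms.
\item[(c)] On a smooth variety, an object whose sheaf is a local system (a {\it lisse} object; we place it in degree $0$) is an admissible variation of mixed Hodge structures. Its connection is regular and defined over $\Qb$, and it induces the de Rham structures on the fibres and on the cohomology. The local system contains a lattice.
\end{description}
We write $\cM(Z,E)$ and $D(Z,E)$ for the categories with coefficients in $E$, and $\cM_E$ for $\cM(\operatorname{Spec}\Qb,E)$. Ranks, duals and tensor products are then taken over $E$. The defect is defined on $\cM_E$. If $\chi^n=1$, then $L_\chi$ is a lisse object whose fibres at $\Qb$-points are isomorphic to the unit object $E$.

Call an object over $\operatorname{Spec}\Qb$ {\it elementary} if, after forgetting the action of $E$, each of its weight graded pieces is a sum of copies of some $\Q(m)$ or has the form $H^1(B)(m)$ for an abelian variety $B$. Elementary objects are stable under subquotients and extensions. The groups $H^0$ and $H^1$ of any variety are elementary.

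\begin{lemma}\label{formal}
\begin{description}
\item[(i)] The defect is additive in exact sequences, and it is unchanged by Tate twists and by extension of scalars to a larger cyclotomic field. Moreover $\delta(M^\vee)=-\delta(M)$ and
$$\delta(M\otimes M')=\rk(M')\,\delta(M)+\rk(M)\,\delta(M').$$
\item[(ii)] Let $\overline M$ be $M$ with the conjugate action of $E$. Then $\delta(\overline M)=-\delta(M)$. In particular $\delta(M_0\otimes_\Q E)=0$ if $M_0$ has rational coefficients.
\item[(iii)] The defect of an elementary object is zero.
\end{description}
\end{lemma}
\begin{proof}
The product of $\Gamma$-values depends linearly on $p_M$. For the constant function $1=\fr{u/n}+\fr{-u/n}$ it is the class of $2\pi i$, by the reflection formula. This gives (i).

For (ii) we may suppose that $M$ is pure of weight $w$. The average of a polarisation under the powers of $\zeta$ is a polarisation, and it gives an isomorphism $\overline M\simeq M^\vee(-w)$. The last assertion follows because $M_0\otimes_\Q E$ is isomorphic to its conjugate.

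For (iii) we are reduced to $M=E$ and to $M=H^1(B)$, where $E$ acts on $B$ up to isogeny. The second case is the theorem on abelian varieties recalled in the Introduction (\cite{Anderson}, \cite{DMOS}, \cite[Th. 4.39]{KaO}).
\end{proof}

By (i), $\delta$ is defined on the Grothendieck group of $\cM_E$. For a complex, $\delta$, $P_u$ and $p$ will denote the alternating sum or product over the cohomology objects.

\subsection{The product formula}

For a constructible function $\varphi$ on $Z(\Qb)$ with values in an abelian group, put $\int_Z\varphi\,de:=\sum_c e(\varphi^{-1}(c))\,c$, where $e$ is the Euler characteristic with compact support. This integral satisfies Fubini's theorem. The next proposition recasts the theorem of Saito and Terasoma in terms of defects. The comparison of their formula with Hodge types goes back to \cite{Fresan} and, for variations over a curve, to Asakura and Fres\'an \cite{AF}.

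\begin{prop}\label{euler}
For $K\in D(Z,E)$, the function $x\mapsto\delta(K_x)$ is constructible and
$$\delta(\RG_c(Z,K))=\int_Z\delta(K_x)\,de .$$
\end{prop}
\begin{proof}
Let first $\cV$ be a lisse object on a smooth connected variety. The function $p_{\cV_x}$ does not depend on $x$. The variation $\det_E\cV$ is polarisable and contains a lattice. The values of its monodromy character are thus algebraic integers all of whose conjugates have modulus one, hence roots of unity. Some power of $\det_E\cV$ therefore has trivial monodromy. Its connection, being regular, is then trivial over $\C$ and so over $\Qb$. It follows that $P_1(\cV_x)$ and $\delta(\cV_x)$ do not depend on $x$. Stratifying $Z$, we obtain the first assertion.

Both sides of the formula are additive in $K$ and in $Z$, so we may suppose that $Z$ is affine, and then that $Z$ is an affine space. Projecting along one coordinate at a time and using base change and Fubini, we reduce to the affine line. By additivity again, it remains to treat a lisse object $\cV$ of rank $r$ on $Z=\mathbb{P}^1\setminus S$, where $S$ has $s\geqslant1$ points. By duality it is equivalent to show that $\delta(\RG(Z,\cV))=(2-s)\,\delta(\cV_x)$.

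Let $\overline{\cV}_u$ be the logarithmic extension to $\mathbb{P}^1$ of the $u$-component of the connection, with exponents in $[0,1)$. Let $\alpha_1,\dots,\alpha_{rs}$ be the exponents of $\overline{\cV}_1$ at all the points of $S$. They are rational, and we enlarge $n$ so that $n\alpha_j\in\Z$. The local monodromies are $E$-linear, so the exponents of $\overline{\cV}_u$ are the $\fr{u\alpha_j}$. Hence $\deg\overline{\cV}_u=-\sum_j\fr{u\alpha_j}$.

The theorem of Saito and Terasoma (\cite[Th. 1]{ST}; we use the normalisation of \cite{Fresan}) gives $P_1(\RG(Z,\cV))$ as a product of three factors. They are the $r$-th power of the same quantity for the constant sheaf, the period of $\det\cV$ evaluated on the relative canonical cycle, and $\prod_j\Gamma(1-\alpha_j)$. The canonical cycle is represented by a zero-cycle of degree $2-s$ on $Z$, and all the fibres of $\det\cV$ have the same period. Thus
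\begin{equation}\label{per}
P_1(\RG(Z,\cV))=(2\pi i)^{r(1-s)}\,P_1(\cV_x)^{2-s}\prod_j\Gamma(1-\alpha_j).
\end{equation}
The Hodge filtration on $H^*(Z,\cV)_u$ comes from the subcomplexes $F^p\overline{\cV}_u\to F^{p-1}\overline{\cV}_u\otimes\Omega^1(\log S)$, and the spectral sequence degenerates at $E_1$ (see \cite[2.14 and 3.11]{SaitoM}). Let $r_p$ and $d_p$ be the rank and the degree of $\Gr_F^p\overline{\cV}_u$. The Riemann-Roch theorem gives
\begin{equation}\label{type}
\begin{split}
p_{\RG(Z,\cV)}(u)&=\sum_p\bigl[p\,(d_p+r_p)-(p+1)(d_p+(s-1)r_p)\bigr]\\
&=r(1-s)+(2-s)\,p_{\cV_x}(u)+\sum_j\fr{u\alpha_j}.
\end{split}
\end{equation}
Comparing (\ref{per}) and (\ref{type}) term by term, we get the required equality.
\end{proof}

By duality, the proposition implies that
\begin{equation}\label{dual}
\delta(\RG(Z,K))=-\int_Z\delta\bigl((\mathbb{D}K)_x\bigr)\,de .
\end{equation}
Twisting by a character $\lambda$ of finite order does not change the stalks, so
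\begin{equation}\label{twist}
\delta(\RG(Z,K\otimes L_\lambda))=\delta(\RG(Z,K)).
\end{equation}

\subsection{Generic vanishing}

Let $G$ be a semi-abelian variety. Its connected algebraic subgroups are defined over $\Qb$. A {\it linear subvariety} of the torus $\Pi(G)$ is a translate of $\Pi(G/H)$, where $H$ is such a subgroup.

To a constructible complex $K$ on $G$ one attaches its Mellin transform $C_K$ (see \cite{GL}, \cite{LMW}). This is a perfect complex over the group algebra of $\pi_1(G)$. Its derived tensor product with a finite-dimensional representation computes the cohomology of $K$ twisted by the corresponding local system. In particular $\dim H^k(G,K\otimes L_\lambda)$ is upper semicontinuous in $\lambda$ for the Zariski topology. We shall use the following theorem in the form given in \cite{LMW}. It rests on work of Gabber-Loeser \cite{GL}, Kr\"amer-Weissauer \cite{KW}, Schnell \cite{Schnell} and Budur-Wang \cite{BW2}.

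\begin{theor}\label{GV}
Let $P$ be a perverse sheaf of $\C$-vector spaces on $G$. There is a finite union of proper linear subvarieties of $\Pi(G)$ outside which $H^i(G,P\otimes L_\lambda)=0$ for all $i\neq0$.
\end{theor}

Let $U$ be smooth and connected. Its Albanese map to a semi-abelian variety $A$ identifies $\Pi(A)$ with the neutral component of $\Pi(U)$. Put $\Sigma^k_m:=\{\chi\in\Pi(U)\mid h^k(\chi)\geqslant m\}$.

\begin{lemma}\label{jump}
Every irreducible component of $\Sigma^k_m$ has the form $\rho\cdot f^*\Pi(G)$, where $\rho$ has finite order and $f:U\to G$ is the composite of the Albanese map with the quotient by a connected subgroup.
\end{lemma}
\begin{proof}
We claim that for any constructible complex $K$ on any $G$, the set where $\dim H^k(G,K\otimes L_\lambda)\geqslant m$ is a finite union of linear subvarieties. Apply Theorem \ref{GV} to all the $\pH^j(K)$. Outside finitely many proper linear subvarieties, the dimension is then the Euler characteristic of $\pH^k(K)$. So the set is either $\Pi(G)$ or contained in their union. On one of them, say $\lambda_0\cdot\Pi(G/H)$, we are looking at the same question for the direct image of $K\otimes L_{\lambda_0}$ on $G/H$. The claim follows by induction on $\dim G$.

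Apply it on $A$ to the direct image of $L_\chi$, for one $\chi$ in each component of $\Pi(U)$. This proves the lemma except for the finiteness of the order of $\rho$, which is \cite[Th. 1.1]{BW1}.
\end{proof}

\subsection{An invariant of modules over the completed group algebra}

Let $G$ be a semi-abelian variety and let $V:=H_1(G)\otimes_\Q E\in\cM_E$. Let $R$ be the completed symmetric algebra of the $E$-vector space underlying $V$, and let $I$ be its maximal ideal. The map $a\mapsto\exp(a)$ identifies $R$ with the completion of $E[\pi_1(G)]$ at the trivial character.

Consider the abelian category of objects $M\in\cM_E$ equipped with a morphism $V\otimes M\to M$ through which $V$ acts by commuting nilpotent operators. On its pro-objects, the inverse limit of the underlying vector spaces is a faithful exact functor to $R$-modules. By a {\it module} we shall mean a pro-object $\cN$ for which this limit is finitely generated over $R$. Modules form an abelian category.

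The Koszul complex $\Lambda^\bullet V\otimes\cN$ of a module is a complex of pro-objects of $\cM_E$. Its homology objects have finite-dimensional limits, so they belong to $\cM_E$. We denote them by $\Tor_a(\cN)$ and we put
$$
\dg(\cN):=\sum_a(-1)^a\,\delta(\Tor_a(\cN)).
$$
This invariant is additive in exact sequences. If the limit of $\cN$ is free over $R$, then $\dg(\cN)=\delta(\cN/V\cN)$.

For a connected subgroup $H\neq0$ of $G$, let $V_H:=H_1(H)\otimes_\Q E\subseteq V$. Call a module {\it negligible} if it is killed by a finite product of ideals $V_HR$. Negligible modules are stable under subquotients and extensions.

\begin{lemma}\label{negl}
If $\cN$ is negligible, then $\dg(\cN)=0$.
\end{lemma}
\begin{proof}
Filtering by the submodules $V_{H_1}\cdots V_{H_j}\cN$, we may suppose that $V_H\cN=0$ for one $H$. The Koszul complex then has a filtration with graded pieces
$$\Lambda^aV_H\otimes\bigl(\Lambda^\bullet(V/V_H)\otimes\cN\bigr)[a].$$
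The complex in parentheses has finite-dimensional homology, since the limit of $\cN$ is finitely generated over $R/V_HR$. In the Grothendieck ring of $\cM_E$, the class $\sum_a(-1)^a[\Tor_a(\cN)]$ is therefore a multiple of $y:=\sum_a(-1)^a[\Lambda^aV_H]$. Now $\rk(y)=0$ because $V_H\neq0$, and $\delta(y)=0$ by Lemma \ref{formal}(ii). By the formula for the defect of a tensor product, every multiple of $y$ has defect zero.
\end{proof}

Our modules come from the logarithm sheaf of Beilinson and Levin (see \cite{HK}). The same device is used in \cite{EH} to put Hodge structures on the homology of abelian covers. We recall the construction.

The origin of $G$ splits $H^0$ off $\RG(G,E)$. This gives a morphism $V^\vee[-1]\to\RG(G,E)$ and, by adjunction, an extension of lisse objects
$$0\to V\to\cL_1\to E\to0$$
on $G$. Put $\cL_m:=\Sym^m\cL_1$. Contraction with $\cL_1\to E$ gives morphisms $\cL_{m+1}\to\cL_m$, and multiplication gives compatible morphisms $V\otimes\cL_m\to\cL_{m+1}$. With the appropriate sign for the extension, the local system of $\cL_m$ is $R/I^{m+1}$, on which $a\in\pi_1(G)$ acts by $\exp(a)$. The two morphisms are then the projection and the multiplication.

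For $K\in D(G,E)$, let $\cN^i(K)$ be the pro-object $\bigl(H^i(G,K\otimes\cL_m)\bigr)_m$. Its limit is $H^i(C_K)\otimes R$, so it is a module. The $\cN^i$ form a cohomological functor.

\begin{lemma}\label{perv}
Let $P\in\cM(G,E)$. Then $\cN^i(P)$ is negligible for $i\neq0$, and
$$\dg(\cN^0(P))=\delta(\RG(G,P)).$$
\end{lemma}
\begin{proof}
Extend scalars to $\C$. Outside the exceptional set of Theorem \ref{GV}, the complex $C_P$ is a vector bundle in degree $0$. For $i\neq0$, the support of $H^i(C_P)$ is thus contained, near the trivial character, in a finite union of subtori $\Pi(G/H)$ with $H\neq0$. After completion, the ideal of $\Pi(G/H)$ is generated by $V_H$. This proves the first assertion.

For large $m$, the Koszul complex
$$
\cdots\to\Lambda^2V\otimes\cL_{m-2}\to V\otimes\cL_{m-1}\to\cL_m\to E\to0
$$
is exact, as one sees on a fibre. Its tensor product with $P$ is a finite resolution of $P$ in $\cM(G,E)$, compatible with the transition morphisms. We obtain a spectral sequence of pro-objects whose first page consists of the Koszul complexes of the $\cN^i(P)$, so that
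$$
E_2^{-a,i}=\Tor_a(\cN^i(P))\ \Longrightarrow\ H^{i-a}(G,P).
$$
Hence $\delta(\RG(G,P))=\sum_i(-1)^i\dg(\cN^i(P))$. The terms with $i\neq0$ vanish by Lemma \ref{negl}.
\end{proof}

\section{Proof of Theorems 1 and 2}

\subsection{Two lemmas on perverse cohomology}

The first lemma replaces a single cohomology group by an Euler characteristic. No vanishing of cohomology is assumed in it.

\begin{lemma}\label{key}
Let $G$ be a semi-abelian variety and let $K\in D(G,E)$. Suppose that the function $\lambda\mapsto\dim H^k(G,K\otimes L_\lambda)$ on $\Pi(G)$ takes its minimum at $\lambda=1$. Then
$$\delta(H^k(G,K))=\delta\bigl(\RG(G,\pH^k(K))\bigr).$$
\end{lemma}
\begin{proof}
Represent $C_K\otimes R$ by a bounded complex $(C^\bullet,d)$ of finite free $R$-modules with $d\equiv0$ modulo $I$. The rank of $C^k$ is $\dim H^k(G,K)$. The minimum of our function is its generic value, which is $\rk C^k-\rk d^{k-1}-\rk d^k$. The hypothesis thus forces $d^{k-1}=d^k=0$. So the limit of $\cN^k(K)$ is the free module $C^k$, and the natural morphism $\cN^k(K)/V\cN^k(K)\to H^k(G,K)$ is an isomorphism. It follows that
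$$\delta(H^k(G,K))=\dg(\cN^k(K)).$$
By Lemma \ref{perv}, the cohomological functor $(\cN^i)$, taken modulo negligible modules, vanishes on $\cM(G,E)$ for $i\neq0$. The truncation triangles of $K$ then show that $\cN^k(K)$ and $\cN^0(\pH^k(K))$ are isomorphic modulo negligible modules. They have the same invariant $\dg$ by Lemma \ref{negl}, and Lemma \ref{perv} finishes the proof.
\end{proof}

\begin{lemma}\label{low}
Let $f:W\to G$ be a non-constant morphism of varieties, with $W$ smooth and connected. Let $P$ be a simple subquotient of $\pH^2(f_*\Q_W)$. Then the cohomology objects of the stalks of $P$ and of $\mathbb{D}P$ are elementary.
\end{lemma}
\begin{proof}
Since $\mathbb{D}P$ is a Tate twist of $P$, it is enough to consider $P$. Extend $f$ to a projective morphism $h:Z\to G$, where $Z$ is smooth and connected and $Z\setminus W$ is a divisor with simple normal crossings. Let $Z^{(a)}$ be the disjoint union of the $a$-fold intersections of its components, with $Z^{(0)}=Z$, and let $h_a:Z^{(a)}\to G$ be the induced morphism.

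The direct image of $\Q_W$ on $Z$ is a successive extension of the complexes $\Q_{Z^{(a)}}(-a)[-a]$. Up to a twist, $P$ is therefore a subquotient of $\pH^{2-a}(h_{a*}\Q)$ for some $a\geqslant0$. By the decomposition theorem, $P[a-2]$ is then a direct factor of $h_{a*}\Q$.

Let $x\in G(\Qb)$. The object $H^i(P_x)$ is zero for $i>0$, and it is a direct factor of $H^{2-a+i}(h_a^{-1}(x))$. So it is elementary unless $a=i=0$. In that case it is zero unless $P$ is supported at $x$, because $P$ is simple. If $P$ is supported at $x$, its stalk equals its costalk, which is a direct factor of the local cohomology $H^2_F(Z,\Q)$, where $F:=h^{-1}(x)$. As $F\neq Z$, this is a sum of copies of $\Q(-1)$.
\end{proof}

\subsection{Deformation of the character}

Fix $k$ and $m$. Let $T=\rho\cdot f^*\Pi(G)$ be an irreducible component of $\Sigma^k_m$, written as in Lemma \ref{jump}. Let $\chi\in T$ be a character of finite order with $h^k(\chi)=m$. Then $\chi=\rho\cdot f^*\lambda$, and $\lambda$ has finite order because $f^*$ is injective. Take $E$ large enough to contain the values of $\rho$ and $\lambda$.

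By the projection formula, the complex $K:=f_*L_\chi$ is isomorphic to $f_*L_\rho\otimes L_\lambda$, and its twists by the characters of $G$ compute the function $h^k$ on $T$. Since $h^k\geqslant m$ on $T$, Lemma \ref{key} applies to $K$. Together with (\ref{twist}) it gives
\begin{equation}\label{main}
\Delta_k(\chi)=\delta\bigl(\RG(G,\pH^k(f_*L_\rho)\otimes L_\lambda)\bigr)=\delta\bigl(\RG(G,\pH^k(f_*L_\rho))\bigr).
\end{equation}
The last term does not involve $\chi$.

\medskip
{\bf Proof of Theorem 1.} The level set $\{h^k=m\}$ is Zariski open in $\Sigma^k_m$. By (\ref{main}), $\Delta_k$ is constant on the torsion points of each of its irreducible components. Two such components which meet have a torsion point in common, because torsion points are Zariski dense in the intersection of two torsion translates of subtori. This proves (i).

The object $H^k(U,L_{\chi^{-1}})$ is the conjugate of $H^k(U,L_\chi)$. Hence $h^k(\chi^{-1})=h^k(\chi)$ and, by Lemma \ref{formal}(ii), $\Delta_k(\chi^{-1})=-\Delta_k(\chi)$. Under the hypothesis of (ii), we get $2\Delta_k(\chi)=0$ from (i). The group $\C^\times/\Qb^\times$ has no torsion, so (ii) follows.

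If $T$ is a torsion translate of a subtorus $T_0$, call {\it order} of $T$ its order as an element of $\Pi(U)/T_0$. We define $N(U)$ as the least common multiple of the orders of the irreducible components of all the $\Sigma^k_m$ with $m\geqslant1$. There are finitely many such components, and they depend only on the homotopy type of $U(\C)$.

Let $\chi$ have order $n$ with $\gcd(n,N(U))\leqslant2$. We may suppose that $m:=h^k(\chi)\geqslant1$. The order of a component $T$ of $\Sigma^k_m$ through $\chi$ divides both $n$ and $N(U)$. It is thus at most $2$, so that $\chi^{-1}\in T$. The set $T\cap\{h^k=m\}$ is Zariski open in $T$, hence connected, and it contains $\chi$ and $\chi^{-1}$. So (iii) follows from (ii). The last assertion of the theorem follows from (iii) and Lemma \ref{ident} below. \qed

\medskip
{\bf Proof of Theorem 2.} Let $m:=h^2(\chi)$. By hypothesis, $\chi$ lies on a component $T=\chi\cdot f^*\Pi(G)$ of $\Sigma^2_m$ of positive dimension. The morphism $f$ is then not constant. By (\ref{main}), we have $\Delta_2(\chi)=\delta(\RG(G,P))$ with $P:=\pH^2(f_*L_\chi)$.

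Let $\pi:W\to U$ be the connected cyclic cover defined by $\chi$. Then $P$ is a direct factor of $\pH^2((f\pi)_*\Q_W)\otimes E$. By Lemma \ref{low}, the stalks of $\mathbb{D}P$ have elementary cohomology. Their defects vanish by Lemma \ref{formal}(iii), and (\ref{dual}) gives $\Delta_2(\chi)=0$. \qed

\section{Consequences for the period conjecture}

We return to a pair $(X,g)$ as in the Introduction. Let $\pi:X^\circ\to U$ be the quotient map, and let $\chi$ be the character of order $n$ such that $L_\chi$ is the $\zeta$-eigenspace of $g^*$ in $\pi_*E$.

\begin{lemma}\label{ident}
There are isomorphisms $H^k_c(U,L_\chi)\simeq H^k(X,g)\simeq H^k(U,L_\chi)$ in $\cM_E$. The conjecture $\GD(H^k(X,g))$ holds if and only if $\Delta_k(\chi^u)=0$ for all $u\in(\Z/n)^\times$.
\end{lemma}
\begin{proof}
The complement of $X^\circ$ has a $g$-stable stratification such that each stratum is fixed pointwise by a non-trivial power of $g$. So no primitive $n$-th root of unity is an eigenvalue of $g^*$ on its cohomology. This gives the first isomorphism. The second is its transpose under Poincar\'e duality, which holds rationally on $X$. Finally, twisting the coefficients by $\zeta\mapsto\zeta^u$ replaces $\chi$ by $\chi^u$ and turns the equality of index $u$ in the conjecture into that of index $1$.
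\end{proof}

\medskip
{\bf Proof of the Corollary.} Let $Y$ be a smooth connected variety and let $F\neq Y$ be a closed subset. The local cohomology groups $H^2_F(Y,\Q)$ and $H^3_F(Y,\Q)$ are elementary. Indeed, removing a subset of codimension two from $Y$ embeds them in $H^0(F')(-1)$ and $H^1(F')(-1)$, where $F'$ is a smooth divisor. By Lemma \ref{formal}(iii), the defect of an eigenspace in $H^2$ is therefore unchanged by restriction to a dense $g$-stable open subset.

Exclude the finitely many covers $U'$ defined by a character with $\Delta_2\neq0$. For the other covers, comparing $X$ and $U'$ with a common open subset gives $\delta(H^2(X,g))=0$. The defects in degrees $0$ and $1$ vanish by Lemma \ref{formal}(iii). Those in degrees $4$, $5$ and $6$ then vanish by the hard Lefschetz theorem for an invariant ample class. The alternating sum of all the defects is zero by Proposition \ref{euler} and Lemma \ref{ident}, so the defect in degree $3$ vanishes too. The same holds for every generator of the Galois group, which gives the equalities of all indices $u$. \qed

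\medskip
Theorem 1 applies to covers with a prescribed branch divisor as follows.

\begin{cor}\label{snc}
Let $Y$ be a smooth connected projective variety and let $D\subseteq Y$ be a divisor with simple normal crossings, possibly empty. There is an integer $N\geqslant1$ with the following property. Let $X$ be the normalisation of $Y$ in a connected cyclic \'etale cover of $Y\setminus D$ of degree $n$, with $\gcd(n,N)\leqslant2$, and let $g$ generate the Galois group. Then $\GD(H^k(X,g))$ holds for every $k$. One integer $N$ serves for all the pairs $(Y,D)$ in an algebraic family.
\end{cor}
\begin{proof}
The variety $X$ has quotient singularities, and $X^\circ$ is the preimage of $Y\setminus D'$, where $D'$ is the union of the components of $D$ along which the cover ramifies. Take for $N$ the least common multiple of the integers $N(Y\setminus D')$, over all the unions $D'$ of components of $D$. In an algebraic family, these open sets have finitely many homotopy types.
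\end{proof}

In particular, for given $(Y,D)$ and for all but finitely many primes $\ell$, every cover of degree $\ell$ satisfies the period conjecture in every degree. In the unramified case the result is a statement about Hodge classes.

\begin{cor}
Let $X\to Y$ be a connected cyclic \'etale cover of degree $n$ of a smooth projective variety, with $\gcd(n,N(Y))\leqslant2$. Let $g$ generate the Galois group and let $r:=\dim_EH^k(X,g)$. Then $\det_EH^k(X,g)\subseteq H^{kr}(X^r,\Q)$ consists of Hodge classes, and their products with $(2\pi i)^{kr/2}$ lie in the de Rham cohomology of $X^r$ over $\Qb$.
\end{cor}
\begin{proof}
The embedding is that of \cite[Lemma 2.1]{MR}, and we may suppose that $r\geqslant1$. As in the proof of Theorem 1, $\chi^u$ and $\chi^{-u}$ lie on a common component $T$ of $\Sigma^k_r$. Since $Y$ is projective, the groups $G$ of Lemma \ref{jump} are abelian varieties. The unitary characters of $T$ with $h^k>r$ thus form a subset of real codimension at least two in the unitary part of $T$, and its complement is connected. On this complement the numbers $\dim H^q(Y,\Omega^p\otimes L_\lambda)$ with $p+q=k$ are upper semicontinuous and have sum $r$, so they are constant.

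Hence $p_M(u)=p_M(-u)=kr/2$ for $M=H^k(X,g)$, which is the first assertion. The conjecture $\GD(M)$, which holds by Theorem 1, now reads $P_u(M)=(2\pi i)^{kr/2}$ for all $u$. This is the second assertion.
\end{proof}

Finally we restate the outcome in the form of \cite[Th. 1]{MR}, with the normalisation of periods used in \cite{Fresan}.

\begin{cor}
Let $(X,g)$ be as in the last assertion of Theorem 1, or as in the Corollary of the Introduction. Let $k\geqslant0$ and $M:=H^k(X,g)$. There are numbers $\beta_u\in\Qb^\times$ such that
$$
\sum_u\psi(u)\log|P_u(M)|=\frac{L'(\psi,0)}{L(\psi,0)}\sum_u\psi(u)\,p_M(u)+\sum_u\psi(u)\log|\beta_u|
$$
for every odd primitive Dirichlet character $\psi$ modulo $n$.
\end{cor}
\begin{proof}
For $a\in\Z/n$, the value of $L(\psi,0)$ and Lerch's formula give
\begin{gather*}
\sum_u\psi(u)\fr{ua/n}=-\overline{\psi}(a)L(\psi,0),\\
\sum_u\psi(u)\log\Gamma(1-\fr{ua/n})=-\overline{\psi}(a)\bigl(L'(\psi,0)+L(\psi,0)\log n\bigr).
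\end{gather*}
Multiply by $\epsilon(a)$, sum over $a$ and use $\GD(M)$. The factors $n^{p_M(u)}$ are absorbed in the $\beta_u$.
\end{proof}

{\bf Remark.} For an arbitrary pair $(X,g)$, the conjecture $\GD(H^k(X,g))$ remains open. For each $U$, Theorem 1 reduces it to the vanishing of finitely many constants, one for each pair of distinct strata exchanged by $\chi\mapsto\chi^{-1}$. The first case we cannot treat is that of a character which forms a $2$-stratum by itself, on a threefold: there is then no direction in which to deform it. We have also worked modulo $\Qb^\times$ throughout, so that, unlike \cite{Fresan} and \cite{KaO}, we say nothing about the field generated by the algebraic factors.

\end{document}
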